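\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=1.3in,top=1.3in,right=1.3in,bottom=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoremintro}{Theorem}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
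\newcommand{\cX}{\mathcal X}

\begin{document}

\title[Retract rationality of complete intersections]{Retract rationality of complete intersections, one prime at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the primes $p$ for which a very general complex complete intersection of large dimension is $p$-retract rational, for every multidegree other than $(d)$ and $(2,d)$. If $d$ is the largest degree, they are exactly the primes $p\geq d$. The obstruction holds in every dimension $n\geq 3$ and in every characteristic, and it forces the degree of any unirational parametrization to be divisible by $\lcm(1,\dots,d-1)$. We also show that the prime divisors of the torsion order of the generic member of a very general pencil of degree $d$ hypersurfaces of large dimension are exactly the primes $p<d$.
\end{abstract}

\maketitle

\section{Introduction}

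An integral variety $X$ over a field $k$ is \emph{retract rational} if the identity of a dense open subset of $X$ factors through an open subset of an affine space. Stably rational varieties have this property. Its failure can be measured as follows. Call $e\geq1$ a \emph{retraction degree} of $X$ if there is a field extension $F/k(X)$ of degree $e$ such that the natural map $\Spec F\to X$ factors, over $k$, through an open subset of an affine space. We write $\rho(X)$ for the greatest common divisor of the retraction degrees, with $\rho(X)=0$ if there are none. Thus $\rho(X)=1$ if $X$ is retract rational, and $\rho(X)$ divides the degree of every unirational parametrization of $X$. For a prime $p$, the variety $X$ is \emph{$p$-retract rational}, in the sense of Merkurjev~\cite{Mer}, if there is a dominant rational map $\P^M\dashrightarrow X$ whose generic fiber has a dense set of closed points of degree prime to $p$. This implies that $p$ does not divide $\rho(X)$.

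For Fano varieties, the main source of lower bounds on $\rho(X)$ is the specialization method of Voisin~\cite{Voi} and Colliot-Th\'el\`ene--Pirutka~\cite{CTP}, developed further in \cite{Tot, Sch19}. One degenerates $X$ to a ``reference variety'' with a nontrivial invariant of zero-cycles, and obtains a divisor of the torsion order of $X$, which in turn divides $\rho(X)$. For instance, Auel, B\"ohning, and Pirutka~\cite{ABP} proved that a very general hypersurface of bidegree $(2,3)$ in $\P^2\times\P^3$ is not stably rational. One of their reference varieties is a cubic surface bundle whose generic fiber carries a nonconstant Brauer class that is unramified on the total space.

Complete intersections were studied by degeneration in \cite{CL, NO, LZ}. For a very general Fano hypersurface of degree $d\geq4$ and dimension $n$, Schreieder~\cite{Sch21} showed that the torsion order is divisible by every $m\leq d-\log_2 n$; see also \cite{LS}. In all of these results, fixing the degrees bounds the dimension. Recently, Hotchkiss~\cite{Hot} for $d\geq 5$, and B\"ohning, von Bothmer, Pirutka, and Zhang~\cite{BBPZ} for $d=4$, removed this restriction for hypersurfaces and the prime $2$.

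Our main result treats all primes at once, and it is optimal in large dimension.

\begin{theoremintro}\label{thm:ci}
Let $2\leq d_1\leq\dots\leq d_c=d$ be a multidegree other than $(d)$ and $(2,d)$. Let $X$ be a very general complete intersection of this multidegree and of dimension $n\geq3$ over an uncountable algebraically closed field $k$.
\begin{enumerate}
\item The integer $\rho(X)$ is divisible by $\lcm(1,\dots,d-1)$.
\item If $k=\C$ and $n$ is sufficiently large in terms of the multidegree, then $X$ is $p$-retract rational if and only if $p\geq d$.
\end{enumerate}
\end{theoremintro}

In particular, $X$ is not stably rational as soon as $d\geq3$. This includes the multidegrees $(3,3)$ and $(2,2,3)$ in every dimension $n\geq 3$. Part (1) is a special case of the following statement.

\begin{theoremintro}\label{thm:sections}
Let $Y\subset\P^N$ be an integral projective variety of dimension $n+1\geq4$ over an uncountable algebraically closed field. Assume that a general linear curve section of $Y$ has positive geometric genus. If $X$ is the intersection of $Y$ with a very general hypersurface of degree $d$, then $\rho(X)$ is divisible by $\lcm(1,\dots,d-1)$.
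\end{theoremintro}

For hypersurfaces we obtain the same answer over a rational function field in one variable, and there it holds for the torsion order itself (see Definition~\ref{def:tor}).

\begin{theoremintro}\label{thm:pencil}
Let $d\geq3$ and $n\geq2$. Let $F,G$ be very general forms of degree $d$ in $n+2$ variables over an uncountable algebraically closed field $k$, and let $X=\{F+sG=0\}\subset\P^{n+1}_{k(s)}$.
\begin{enumerate}
\item The torsion order of $X$ is divisible by $\lcm(1,\dots,d-1)$.
\item If $k=\C$ and $n$ is sufficiently large in terms of $d$, then the primes dividing the torsion order of $X$ are exactly those less than $d$.
\end{enumerate}
\end{theoremintro}

The proof has three parts. In \S\ref{sec:ref}, we use reference varieties having an open subset fibered over a curve of positive genus. We specialize rational curves rather than zero-cycles. Since these curves cannot move in the base, an obstruction on the generic fiber is enough, and no class needs to be unramified on the total space. The specialization of chains of rational curves is well known, see \cite{Kol}; degenerations have recently been used in \cite{A1} to obstruct $\A^1$-connectedness of varieties whose zero-cycles give no obstruction.

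In \S\ref{sec:chain}, we supply the generic fibers. They are the hypersurfaces
\[
g(x_1,x_2)+sy_1^m+y_1y_2^m+\dots+y_{r-1}y_r^m=0
\]
over $k(s)$, where $g=0$ is an elliptic curve, and we show that their torsion order is divisible by $m$ for all $r$. Degenerating a cyclic cover to a cone over its branch locus is a familiar device over nonclosed fields, see \cite{Mad, CL, CT18}, but there each step consumes a new parameter of the ground field. Here the same parameter $s$ serves at every step. Working with the diagonal of an open variety follows \cite{LS, LZ}.

In \S\ref{sec:large}, we handle the primes $p\geq d$ by keeping track of degrees in the classical unirationality construction of Morin and Predonzan, see \cite{PS}.

We do not settle the cases of cubic hypersurfaces or of multidegree $(2,3)$ over $\C$; for cubic threefolds, see \cite{EFS}. Nor does our argument decide whether the varieties in Theorem~\ref{thm:ci} admit a decomposition of the diagonal.

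\section{Reference varieties fibered over a curve}\label{sec:ref}

\begin{defi}\label{def:tor}
Let $V$ be an integral variety over a field $\kappa$, not necessarily smooth or proper. We write $\delta_V\in\CH_0(V_{\kappa(V)})$ for the class of the rational point given by the diagonal. A class in $\CH_0(V_{\kappa'})$, for a field extension $\kappa'/\kappa$, is \emph{constant} if it comes from $\CH_0(V)$. The \emph{torsion order} $\Tor(V)$ is the least $e\geq1$ such that $e\delta_V$ is constant, and is $0$ if there is no such $e$.
\end{defi}

For proper varieties this is the torsion order of \cite{CL}, except that we write $0$ in place of $\infty$.

Suppose that $X$ is proper over an infinite field $K$ and that $e$ is a retraction degree, so that $\Spec F\to X$ factors through a point $a\in W(F)$ of an open subset $W$ of affine space. Choose $b\in W(K)$. Restricting $W\to X$ to a line through $a$ and $b$ gives a morphism
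\begin{equation}\label{eq:curve}
\gamma:\P^1_F\to X
\end{equation}
such that $\gamma(0)$ is the natural map $\Spec F\to X$ and $\gamma(\infty)$ comes from $X(K)$. Taking the norm from $F$ to $K(X)$ shows that $\Tor(X)$ divides $e$. We will use the curve \eqref{eq:curve} itself.

Two $E$-points $P,P'$ of a scheme $Y$ over a field $E$ are \emph{linked} if there are $E$-points $P=P_0,P_1,\dots,P_l=P'$ and $E$-morphisms $\gamma_i:\P^1_E\to Y$ with $\gamma_i(0)=P_{i-1}$ and $\gamma_i(\infty)=P_i$. We recall why this relation specializes.

\begin{lemm}\label{lem:linked}
Let $O$ be a discrete valuation ring with fraction field $F$ and residue field $E$, let $\cX$ be a projective $O$-scheme, and let $\gamma:\P^1_F\to\cX_F$ be a morphism. Then the reductions of $\gamma(0)$ and $\gamma(\infty)$ are linked in $\cX_E$.
\end{lemm}

\begin{proof}
The rational map $\P^1_O\dashrightarrow\cX$ becomes a morphism after finitely many blow ups at closed points of the special fiber \cite[Thm.~9.2.7]{Liu}, and the sections $0$ and $\infty$ lift to the resulting surface. So it suffices to show that any two $E$-points of the special fiber are linked at each stage. This is clear for $\P^1_O$. Let $\Sigma'\to\Sigma$ be one of the blow ups. A nonconstant morphism $\P^1_E\to\Sigma$ lifts to $\Sigma'$. Two distinct $E$-points of $\Sigma'$ with the same image lie on the exceptional curve, which is then $\P^1_E$. Hence the property passes from $\Sigma$ to $\Sigma'$.
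\end{proof}

\begin{prop}\label{prop:ref}
Let $A$ be an excellent discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. Let $\cX$ be a flat projective $A$-scheme with geometrically integral generic fiber $X$. Assume that $\cX_k$ has an integral open subscheme $U$ with a dominant morphism $\pi:U\to S$ to a smooth projective curve of positive genus. Let $V$ be the generic fiber of $\pi$. Then $\Tor(V)$ divides $\rho(X_{\overline K})$.
\end{prop}

\begin{proof}
Let $e$ be a retraction degree of $X_{\overline K}$. We may replace $K$ by a finite extension, and $A$ by a localization of its integral closure, without changing the special fiber. We may thus assume that there are an extension $F/K(X)$ of degree $e$ and a curve $\gamma$ as in \eqref{eq:curve}.

The local ring of $\cX$ at the generic point of $U$ is an excellent discrete valuation ring, with fraction field $K(X)$ and residue field $k(U)$. Its integral closure in $F$ is finite over it. Hence $e=\sum_j e_j[E_j:k(U)]$, where the $E_j$ are the residue fields of the extensions of the valuation to $F$ and the $e_j$ are the ramification indices. Note that $k(U)$ is the function field of $V$. By taking norms, it suffices to prove that $\delta_V$ vanishes in $\CH_0(V_E)$ for each $E=E_j$.

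The inclusions $k(S)\subset k(U)\subset E$ define a point $\eta\in S(E)$, and $V_E$ is the closed subscheme $\pi_E^{-1}(\eta)$ of $U_E$. The reduction $P_0$ of $\gamma(0)$ is the diagonal point of $V_E$. The reduction of $\gamma(\infty)$ comes from $\cX_k(k)$, so it does not lie in $V_E$. Link these two points by $\gamma_1,\dots,\gamma_l$ using Lemma~\ref{lem:linked}, and let $j$ be the first index with $P_j\notin V_E$.

For $1\leq i\leq j$, the open subset $T_i=\gamma_i^{-1}(U_E)$ of $\P^1_E$ contains $0$. As $S$ has positive genus, $\pi_E\circ\gamma_i$ is constant on $T_i$, with value $\eta$. So $\gamma_i$ restricts to a proper morphism $T_i\to V_E$. If $i<j$, then $\infty\in T_i$ and $[0]=[\infty]$ in $\CH_0(T_i)$. If $i=j$, then $\infty\notin T_i$ and $[0]=0$ in $\CH_0(T_i)$. Pushing forward, we obtain
\[
[P_0]=\dots=[P_{j-1}]=0\quad\text{in }\CH_0(V_E).\qedhere
\]
\end{proof}

We now describe the generic fibers that we will use. Fix an algebraically closed field $k$ and an integer $m\geq2$. Let $g(x_1,x_2)$ be a Weierstrass polynomial over the prime field, monic of degree $2$ in $x_2$, that defines an elliptic curve. For $r\geq1$, put
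\begin{equation}\label{eq:chain}
\Phi_r=g(x_1,x_2)+sy_1^m+y_1y_2^m+\dots+y_{r-1}y_r^m,
\end{equation}
and let $V_r\subset\A^2\times\Gm^r$ be the hypersurface $\Phi_r=0$ over $k(s)$. It is geometrically integral. Indeed, $\Phi_r$ is monic in $x_2$, and as a polynomial in $x_1,x_2$ it is again in Weierstrass form, hence irreducible over any field containing its coefficients.

The following result is proved in \S\ref{sec:chain}.

\begin{theo}\label{thm:chain}
Let $K/k(s)$ be a field extension that carries a discrete valuation, trivial on $k$, with uniformizer $s$ and residue field $k$. Then $m$ divides $\Tor(V_{r,K})$ for all $r\geq1$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
We must show that every $m$ with $2\leq m\leq d-1$ divides $\rho(X)$. Fix such an $m$, and put $r=n-2\geq1$. Let $k$ be the ground field and let $k_0\subset k$ be a countable algebraically closed subfield over which $Y$ is defined.

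Choose coordinates $z_0,\dots,z_{N-n},v_1,\dots,v_n$ on $\P^N$ over $k_0$ such that $C=Y\cap\{v=0\}$ is a general linear section. By Bertini's theorem, $C$ is an integral curve and the intersection is transverse at its generic point. Let $S$ be the normalization of $C$. We may choose $z_0,z_1$ so that $s=z_1/z_0$ is a rational function on $C$ with a simple zero at some smooth point. From now on we work in the chart $z_0=1$ and write $v=(x_1,x_2,y_1,\dots,y_r)$. The polynomial $\Phi_r$, with $s=z_1$, has degree $m+1\leq d$.

Let $H(z,v)$ be a polynomial of degree $d$ whose coefficients lie in $k$ and are algebraically independent over $k_0$. Put $A=k[\epsilon]_{(\epsilon)}$ and $K=k(\epsilon)$. Consider the subscheme of $\A^N_A$ defined by
\begin{equation}\label{eq:family}
(z,\epsilon v)\in Y,\qquad \Phi_r(z,v)+\epsilon H(z,v)=0.
\end{equation}
Over $K$, after rescaling $v$, this is the affine part of the section $X'$ of $Y_K$ by a form of degree $d$ whose coefficients are algebraically independent over $k_0$. In particular, $X'$ is geometrically integral. Let $\cX\subset\P^N_A$ be the closure of the generic fiber of \eqref{eq:family}. It is flat over $A$, with generic fiber isomorphic to $X'$.

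The projection $v:Y\cap\A^N\to\A^n$ is smooth along a dense open subset $C^\circ\subset C$. The first condition in \eqref{eq:family} defines its base change along $(v,\epsilon)\mapsto\epsilon v$. This scheme is therefore smooth over $A$ along the open subset $C^\circ\times\A^n$ of its special fiber, and $\Phi_r$ is a nonzero function on that open subset. So \eqref{eq:family} is flat over $A$, and agrees with $\cX$, near
\[
U=\{\Phi_r=0\}\subset C^\circ\times\A^2\times\Gm^r.
\]
The projection $U\to S$ is flat with generic fiber $V_{r,k(S)}$, so $U$ is integral. By Theorem~\ref{thm:chain} and Proposition~\ref{prop:ref}, $m$ divides $\rho(X'_{\overline K})$.

Finally, let $X$ be the section of $Y$ by any form of degree $d$ over $k$ with coefficients algebraically independent over $k_0$. This condition excludes only a countable union of proper closed sets of forms. Since $k$ is uncountable, there is a field isomorphism $\overline K\to k$ over $k_0$ taking the equation of $X'$ to that of $X$. Hence $\rho(X)=\rho(X'_{\overline K})$.
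\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}(1)]
Take all coefficients of the equations of $X$ algebraically independent over the prime field. Let $Y$ be cut out by the first $c-1$ equations, and let $k_0$ be the algebraic closure of the field generated by their coefficients. The canonical bundle of a general curve section of $Y$ is $\mathcal O\bigl(\sum_{i<c}(d_i-1)-2\bigr)$. The hypothesis on the multidegree says that $\sum_{i<c}(d_i-1)\geq2$. So this curve has positive genus, and the preceding proof applies.
\end{proof}

\begin{rema}
Proposition~\ref{prop:ref} also gives examples over $\Q$. Let $d,n\geq3$, and let $X\subset\P^{n+2}_{\Q}$ be any smooth complete intersection defined by two integral forms congruent modulo $2$ to
\begin{gather*}
z_0z_2^2+z_0^2z_2+z_1^3,\\
z_0^{d-3}(z_0x_2^2+z_0^2x_2+x_1^3)+z_1y_1^{d-1}+y_1y_2^{d-1}+\dots+y_{n-3}y_{n-2}^{d-1}.
\end{gather*}
Taking for $A$ the Witt vectors of $\overline{\mathbb F}_2$, and identifying $\overline K$ with $\C$, we find that $d-1$ divides $\rho(X_\C)$.
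\end{rema}

\section{Chains of cyclic covers}\label{sec:chain}

In this section, we prove Theorem~\ref{thm:chain}. The integer $m\geq2$ is fixed and may be divisible by the characteristic. For an integral variety $V$ over a field $\kappa$, let $o(V)$ be the order of $\delta_V$ in the quotient of $\CH_0(V_{\kappa(V)})/m$ by the constant classes. It divides both $m$ and $\Tor(V)$.

We will use that $\CH_0(V)\to\CH_0(V_{\kappa'})$ is bijective when $\kappa'/\kappa$ is purely transcendental. Surjectivity follows from homotopy invariance and localization, and injectivity from specialization \cite[\S\S1.8, 1.9, 20.3]{Ful}.

\begin{lemm}\label{lem:o}
\begin{enumerate}
\item If $\kappa'/\kappa$ is a field extension and $V_{\kappa'}$ is integral, then $o(V_{\kappa'})$ divides $o(V)$.
\item Let $\mathcal V$ be a flat separated scheme of finite type over a discrete valuation ring, with integral generic fiber $V$ and integral special fiber $V'$. Then $o(V')$ divides $o(V)$.
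\end{enumerate}
\end{lemm}

\begin{proof}
The first statement follows by pulling back a relation. For the second, let $O$ be the local ring of $\mathcal V$ at the generic point of $V'$. It is a discrete valuation ring with the same uniformizer as the base. The specialization map \cite[\S20.3]{Ful} for $\mathcal V_O$ sends $\delta_V$ to $\delta_{V'}$ and constant classes to constant classes.
\end{proof}

\subsection{One cyclic cover}\label{subsec:cover}

Let $\kappa$ be a field and let $Q$ be a nonempty open subset of an affine space of dimension at least $2$ over $\kappa$. Let $f$ be a nonzero regular function on $Q$ whose zero scheme $Z$ is integral. Put $L=\kappa(\tau)$ and consider the $L$-schemes
\[
\overline W=\{f=\tau y^m\}\subset Q_L\times\A^1,\qquad W=\overline W\cap\{y\neq0\}.
\]
The complement of $W$ in $\overline W$ is $Z_L$. The scheme $W$ is the generic fiber of the dominant morphism $f/y^m:Q\times\Gm\to\A^1$. So $W$ is integral, and its function field $\kappa(Q)(y)$ is purely transcendental over the smaller field $\kappa$.

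We need the following specialization map, which is constructed in \S\ref{sec:app}.

\begin{lemm}\label{lem:sigma}
Let $O\supset\kappa[\tau]_{(\tau)}$ be a discrete valuation ring, essentially of finite type over $\kappa$, with uniformizer $\tau$, fraction field $L'$, and residue field $\kappa'$. There is a homomorphism
\[
\sigma:\CH_0(\overline W_{L'})\to\CH_0(Z_{\kappa'})/m
\]
with the following properties.
\begin{enumerate}
\item It takes classes coming from $\CH_0(\overline W)$ to classes coming from $\CH_0(Z)$.
\item If $(q,y)\in\overline W(L')$, and $q$ extends to an $O$-point of $Q$ whose reduction $\bar q$ lies in $Z(\kappa')$, then $\sigma[(q,y)]=[\bar q]$.
\end{enumerate}
\end{lemm}

\begin{prop}\label{prop:step}
The integer $o(Z)$ divides $o(W)$.
\end{prop}

\begin{proof}
Put $e=o(W)$ and $L'=L(W)=\kappa(Q)(y)$. Let $\delta$ be the class of the diagonal point in $\CH_0(\overline W_{L'})$. By the localization sequence
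\[
\CH_0(Z_{L'})\to\CH_0(\overline W_{L'})\to\CH_0(W_{L'})\to0,
\]
we can write
\[
e\delta=\alpha+m\beta+\theta\quad\text{in }\CH_0(\overline W_{L'}),
\]
where $\alpha$ comes from $\CH_0(\overline W)$ and $\theta$ comes from $\CH_0(Z_{L'})$. Now $Z$ is defined over $\kappa$, and $L'/\kappa$ is purely transcendental. So $\theta$ comes from $\CH_0(Z)$, hence from $\CH_0(\overline W)$, and we may absorb it into $\alpha$.

Let $O\subset L'$ be the local ring of $Q\times\Gm$ at the generic point of $Z\times\Gm$. Its residue field is $\kappa'=\kappa(Z)(y)$, and $\tau=f/y^m$ is a uniformizer. By Lemma~\ref{lem:sigma}(2), $\sigma(\delta)$ is the image of $\delta_Z$. By Lemma~\ref{lem:sigma}(1), the class $e\delta_Z$ is therefore constant modulo $m$ over $\kappa'$. Since $\kappa'/\kappa(Z)$ is purely transcendental, the same holds over $\kappa(Z)$.
\end{proof}

\subsection{Induction on the length of the chain}

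\begin{prop}\label{prop:induction}
For all $r\geq1$, the $k(s)$-variety $V_r$ satisfies $o(V_r)=m$.
\end{prop}

\begin{proof}
Let $Z=\{g=0\}\subset\A^2_k$, the complement of the origin in an elliptic curve $E$. The quotient of $\CH_0(Z_{k(E)})$ by the constant classes is
\[
\Pic(E_{k(E)})/\Pic(E)=E(k(E))/E(k)=\End(E),
\]
and $\delta_Z$ corresponds to the identity. The identity is a primitive element of the lattice $\End(E)$, as it has degree one. Hence $o(Z)=m$. Proposition~\ref{prop:step}, with $\kappa=k$, $Q=\A^2$, $f=-g$, and $\tau=s$, gives $o(V_1)=m$.

Now let $r\geq2$, and put $w_i=(-m)^{r-1-i}$ for $0\leq i\leq r-1$. Extend scalars along the embedding
\[
k(s)\to k(s,\tau),\qquad s\mapsto\tau^{w_0}s,
\]
and substitute $\tau^{w_i}y_i$ for $y_i$, for $1\leq i\leq r-1$. We have $w_{i-1}+mw_i=0$ in this range, and $w_{r-1}=1$. So the equation of $V_r$ becomes
\[
\Phi_{r-1}+\tau\,y_{r-1}y_r^m=0.
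\]
This is the variety $W$ of \S\ref{subsec:cover} for
\[
\kappa=k(s),\qquad Q=\A^2\times\Gm^{r-1},\qquad f=-\Phi_{r-1}/y_{r-1},\qquad Z=V_{r-1}.
\]
By Proposition~\ref{prop:step}, $o(V_{r-1})$ divides $o(W)$. By Lemma~\ref{lem:o}(1), $o(W)$ divides $o(V_r)$. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Let $\ord$ be the given valuation of $K$. Define a discrete valuation on $K(\tau)$ by
\[
\sum\nolimits_i a_i\tau^i\longmapsto\min\nolimits_i\bigl(m^r\ord(a_i)+i\bigr),
\]
and let $O$ be its valuation ring. Put $t=s/\tau^{m^r}$. The monomials $s^j\tau^i$ of value zero are the powers of $t$, so $O$ contains $k(t)$ and has residue field $k(t)$.

Substitute $\tau^{(-1)^im^{r-i}}y_i$ for $y_i$, for $1\leq i\leq r$. This turns \eqref{eq:chain} into the same polynomial with $t$ in place of $s$. Hence $V_{r,K(\tau)}$ has a flat model over $O$ whose special fiber is $V_r$, with the parameter renamed $t$. By Proposition~\ref{prop:induction} and Lemma~\ref{lem:o}, $m$ divides $o(V_{r,K(\tau)})$, hence $o(V_{r,K})$, hence $\Tor(V_{r,K})$.
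\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pencil}(1)]
Let $2\leq m\leq d-1$ and $r=n-1$. Choose polynomials $H_0,H_1$ of degree $d$ in $x_1,x_2,y_1,\dots,y_r$ over $k$, with coefficients algebraically independent over the prime field. Since $\Phi_r$ is linear in $s$, the equation
\[
\Phi_r+\epsilon(H_0+sH_1)=0
\]
defines the generic member $X'$ of a pencil of hypersurfaces of degree $d$ over $\Omega=\overline{k(\epsilon)}$. The coefficients of this pencil are algebraically independent over the prime field. As in the proof of Theorem~\ref{thm:sections}, it suffices to show that $m$ divides $\Tor(X')$.

A relation expressing that $e\delta_{X'}$ is constant already holds over $K(s)$, for some finite extension $K/k(\epsilon)$. Choose a discrete valuation of $K$ above $\epsilon=0$. Its Gauss extension to $K(s)$ has residue field $k(s)$. The equation defines a flat model in $\A^2\times\Gm^r$ over the valuation ring, with special fiber $V_r$. By Lemma~\ref{lem:o}(2) and Proposition~\ref{prop:induction}, $m$ divides $e$.
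\end{proof}

\section{The remaining primes}\label{sec:large}

In this section, all fields have characteristic zero. We say that a finitely generated extension $F/K$ is \emph{$p$-split} if some smooth $K$-variety with function field $F$ has a closed point of degree prime to $p$. By the moving lemma for zero-cycles \cite[p.~599]{CT05}, such points are then dense in every smooth model. So a $K$-variety $X$ is $p$-retract rational if and only if $K(X)$ has a $p$-split extension that is purely transcendental over $K$.

If $F/K$ is $p$-split and $F\otimes_KK'$ is a domain, then its fraction field is $p$-split over $K'$. Moreover, a tower of $p$-split extensions is $p$-split. Indeed, take a smooth morphism of smooth models and a closed point of degree prime to $p$ in its generic fiber. The closure of this point is finite and flat over a dense open subset of the base, and we restrict it to a closed point of degree prime to $p$ in that subset.

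\begin{lemm}\label{lem:planes}
Let $G_1,\dots,G_c$ be forms of positive degrees $e_1,\dots,e_c$ on $\P^a_K$, and let $p>\max_i e_i$ be a prime. Let $a'\geq0$, put $h=\sum_i\binom{a'+e_i}{a'}$, and assume that $a\geq a'+h$. Then the $G_i$ vanish on an $a'$-plane defined over an extension of $K$ of degree prime to $p$.
\end{lemm}

\begin{proof}
Suppose that the $G_i$ vanish on the span of $j$ independent points, with $0\leq j\leq a'$. We look for one more point in a complementary linear subspace, which has dimension $a-j\geq h$. Vanishing on the enlarged span is a system of at most $h$ homogeneous equations, each of degree between $1$ and $p-1$. After adding linear equations, the refined intersection product \cite[\S6.1]{Ful} gives a zero-cycle on the solution set whose degree is the product of these degrees. So there is a solution over an extension of degree prime to $p$.
\end{proof}

\begin{prop}\label{prop:large}
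For all positive integers $d_1,\dots,d_c$, there are integers $a\geq0$ and $N_0\geq a+c+2$ with the following property. Let $N\geq N_0$ and let $\Lambda\subset\P^N$ be a coordinate $a$-plane. Let $F_1,\dots,F_c$ be forms of degrees $d_1,\dots,d_c$ over a field $K$ that vanish on $\Lambda$, and whose remaining coefficients are algebraically independent over $\Q$. Then $X=\{F_1=\dots=F_c=0\}$ is geometrically integral, and it is $p$-retract rational over $K$ for every prime $p\geq\max_id_i$.
\end{prop}

\begin{proof}
By Bertini's theorem, $X$ is a complete intersection that is smooth outside $\Lambda$. As $\Lambda$ has codimension at least $2$ in $X$, it follows that $X$ is geometrically normal and connected, hence geometrically integral. By base change, we may assume that $K$ is generated by the coefficients of the $F_i$.

We use induction on $\sum d_i$, the case $c=0$ being clear. If some $d_i=1$, we use $F_i$ to eliminate a coordinate vanishing on $\Lambda$, and apply the induction hypothesis to the other equations. Assume then that all $d_i\geq2$. Let $a',N_0'$ be the integers attached to $d_1-1,\dots,d_c-1$, and put
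\[
h=\sum\nolimits_i\binom{a'+d_i-1}{a'},\qquad a=\max(N_0',\,a'+h),\qquad N_0=a+h+c+2.
\]

Write the coordinates as $(u_0,\dots,u_a,w_1,\dots,w_{N-a})$, with $\Lambda=\{w=0\}$. For $b=(1,b_2,\dots,b_{N-a})$ in $B=\A^{N-a-1}$, define forms $F_{i,b}$ of degree $d_i-1$ by
\[
F_i(u,\lambda b)=\lambda F_{i,b}(u,\lambda).
\]
Let $X_b\subset\P^{a+1}$ be their zero scheme. For generic $b$, this is the generic fiber of the projection of $X$ from $\Lambda$. Two observations will be used. First, for fixed $b$ the linear map $F_i\mapsto F_{i,b}$ is surjective, since it sends $w_1G(u,w_1)$ to $G$. Second,
\begin{equation}\label{eq:linear}
F_{i,b}(u,0)=\sum\nolimits_j b_j\frac{\partial F_i}{\partial w_j}(u,0).
\end{equation}

Let $I$ be the $\Q$-variety of triples $((F_i),b,\Lambda')$, where the $F_i$ vanish on $\Lambda$ and $\Lambda'$ is an $a'$-plane contained in $X_b\cap\{\lambda=0\}$. By the first observation, $I$ is a vector bundle over the product of $B$ and a Grassmannian. In particular, it is smooth and integral. Let $K_1$ be its function field. We claim the following.
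\begin{enumerate}
\item[(a)] $K_1$ is a $p$-split extension of $K(b)$.
\item[(b)] $K_1$ is purely transcendental over $K$.
\item[(c)] $X_b$ is geometrically integral and becomes $p$-retract rational over $K_1$.
\end{enumerate}

For (a), the generic fiber of the map forgetting $\Lambda'$ is smooth, and it has a point of degree prime to $p$ by Lemma~\ref{lem:planes}. For (b), fix generic $(F_i)$ and $\Lambda'$. By \eqref{eq:linear}, the condition on $b$ consists of $h$ affine linear equations in $N-a-1\geq h$ unknowns. The coefficient of $b_j$ is the restriction of $(\partial F_i/\partial w_j)_i$ to $\Lambda'$. These are independent generic vectors, so the system has rank $h$ and its solutions form an affine space. For (c), move $\Lambda'$ to a coordinate subspace by a linear transformation defined over the function field of the Grassmannian. By the first observation, the $F_{i,b}$ over $K_1$ are then forms vanishing on this subspace whose remaining coefficients are algebraically independent. Since $a+1\geq N_0'$, the induction hypothesis applies.

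By (c), the field $K_1(X_b)$ has a $p$-split extension that is purely transcendental over $K_1$, hence over $K$ by (b). By (a), $K_1(X_b)$ is $p$-split over $K(b)(X_b)=K(X)$. So $X$ is $p$-retract rational.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:ci}(2) and~\ref{thm:pencil}(2)]
In view of the first parts, it remains to treat the primes $p\geq d$.

Fix a multidegree and an integer $a$. For $N$ large, any tuple of complex forms of this multidegree on $\P^N$ vanishes on some $a$-plane, by Lemma~\ref{lem:planes}. So the action map
\[
\mathrm{GL}_{N+1}\times\{\text{tuples vanishing on }\Lambda\}\to\{\text{all tuples}\}
\]
is a dominant morphism of integral $\Q$-varieties. A complex tuple with algebraically independent coefficients is therefore the image of a complex point lying over the generic point of the source. In other words, after a change of coordinates it vanishes on $\Lambda$ and its remaining coefficients are algebraically independent.

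Proposition~\ref{prop:large} now gives Theorem~\ref{thm:ci}(2). For Theorem~\ref{thm:pencil}(2), apply the same change of coordinates to the pair $(F,G)$. Then Proposition~\ref{prop:large} applies to $F+sG$ over $K=\C(s)$. So $X$ has a retraction degree prime to $p$, and $\Tor(X)$ divides it.
\end{proof}

\section{Appendix: Specialization to the branch locus}\label{sec:app}

Here we prove Lemma~\ref{lem:sigma}. The projection $\overline W_{L'}\to Q_{L'}$ is finite. Given a zero-cycle $\zeta$ on $\overline W_{L'}$, push it forward to $Q_{L'}$, take the closure in $Q_O$, and intersect with $\tau=0$. This defines a zero-cycle $\spe(\zeta)$ on $Q_{\kappa'}$. Let $\sigma(\zeta)\in\CH_0(Z_{\kappa'})/m$ be the class of the part of $\spe(\zeta)$ that is supported on $Z_{\kappa'}$.

Property (2) is immediate. Property (1) holds because the construction commutes with the flat extension $\kappa[\tau]_{(\tau)}\subset O$, in which $\tau$ remains a uniformizer. It remains to show that $\sigma$ vanishes on rational equivalences.

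Let $C\subset\overline W_{L'}$ be an integral closed curve and let $\varphi\in L'(C)^*$. Let $\mathcal C$ be the normalization, in $L'(C)$, of the closure of the image of $C$ in $Q_O$. The morphism $\nu:\mathcal C\to Q_O$ is finite, and the generic fiber of $\mathcal C$ is the normalization of $C$. For a prime divisor $D\subset\mathcal C$, consider the tame symbol
\[
\partial_D(\psi,\varphi)=(-1)^{\ord_D\psi\,\ord_D\varphi}\,
\bigl(\psi^{\ord_D\varphi}\varphi^{-\ord_D\psi}\bigr)\big|_D,
\]
which is multiplicative in each argument. The reciprocity law for tame symbols \cite[Prop.~1]{Kato} says that
\[
\sum\nolimits_D\dv_D\partial_D(\tau,\varphi)=0
\]
as a cycle of codimension two on $\mathcal C$.

If $D$ is not contained in the special fiber, then $\partial_D(\tau,\varphi)=\tau^{\ord_D\varphi}$. The sum of the corresponding terms pushes forward to $\spe(\dv\varphi)$. Therefore
\begin{equation}\label{eq:rec}
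\spe(\dv\varphi)=-\sum\nolimits_D\nu_*\dv_D\partial_D(\tau,\varphi),
\end{equation}
where $D$ now runs over the components of the special fiber. We examine each term.

If $\nu(D)\subset Z_{\kappa'}$, the term is a rational equivalence on $Z_{\kappa'}$.

Otherwise, $f$ is a unit at the generic point of $D$. Then $y$ is a nonzero function on $C$ and $\tau=fy^{-m}$, so that
\[
\partial_D(\tau,\varphi)=(f|_D)^{\ord_D\varphi}\,\partial_D(y,\varphi)^{-m}.
\]
Up to $m$ times a zero-cycle, the term in \eqref{eq:rec} is thus a multiple of $\nu_*\dv_D(f)$. This last cycle is supported on $Z_{\kappa'}$. It represents the image of $\nu_*[D]$ under the Gysin homomorphism
\[
\CH_1(Q_{\kappa'})\to\CH_0(Z_{\kappa'})
\]
of the Cartier divisor $Z$, see \cite[\S2.6]{Ful}. But $\CH_1(Q_{\kappa'})=0$, because $Q$ is open in an affine space of dimension at least $2$.

Hence every term of \eqref{eq:rec} contributes zero to $\CH_0(Z_{\kappa'})/m$, and $\sigma(\dv\varphi)=0$. \qed

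\end{document}
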